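\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
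\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Gd}{\check{G}}
\newcommand{\Ld}{\check{L}}
\newcommand{\Td}{\check{T}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\SU{{\rm SU}}
\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}
\def\Spin{{\rm Spin}}
\def\Hom{{\rm Hom}}
\def\Fr{{\rm Fr}}
\def\tr{{\rm tr}}
\def\vol{{\rm vol}}

\begin{document}

\subjclass{Primary 11F70; Secondary 22E50, 22E55}

\title[Parameters of distinguished representations]
{Parameters of distinguished representations: function field case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a local field $F$ of positive characteristic, and $H$ any connected reductive subgroup. The roots of $G$ and $H$ determine a rational cocharacter $\kappa$ of the dual group and a subgroup $M$ of its centralizer. We prove that the Genestier--Lafforgue parameter of every $H$-distinguished representation is the twist by $\kappa$ of a parameter with values in $M$. The latter comes from a tempered parameter if the representation occurs in $L^2(H(F)\backslash G(F))$. For symmetric pairs in odd characteristic we identify $M$ with the dual group of $H\backslash G$, and $\kappa$ with the cocharacter given by its Arthur $\SL_2$. For all these pairs, this proves the conjecture of Sakellaridis and Venkatesh on the support of the Plancherel measure, at the level of semisimple parameters.
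\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F=\F_q((t))$, let $G$ be a split connected reductive group over $F$ with complex dual group $\Gd$, and let $H\subset G$ be a connected reductive subgroup defined over $F$, not necessarily split. Put $X=H\backslash G$. An irreducible smooth representation $\pi$ of $G(F)$ is called \emph{distinguished} if
$$\Hom_{H(F)}(\pi,\C)\neq 0.$$
We fix an isomorphism $\overline{\Q}_\ell\cong\C$ with $\ell\nmid q$. Genestier and Lafforgue \cite{GL} attach to every $\pi$ a semisimple parameter $\phi_\pi:W_F\rightarrow\Gd$. We ask which parameters belong to distinguished representations.

Our starting point is the paper \cite{Pr} of Prasad. He proves that, for $n>1$, a cuspidal representation of $\GL_{2n}(\F_q)$ has a vector fixed by $\GL_n(\F_q)\times\GL_n(\F_q)$, or by $\GL_n(\F_{q^2})$, exactly when it is self-dual. The two subgroups give the same answer because they become conjugate after basechange. Over a local field, the necessary condition for both is that the parameter be symplectic.

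What should replace the symplectic group in general is the subject of a conjecture of Sakellaridis and Venkatesh \cite[Conjecture 16.2.2]{SV}. A spherical variety $X$ has a dual group $\Gd_X$ and a homomorphism $\Gd_X\times\SL_2\rightarrow\Gd$. The representations occurring in $L^2(X)$ should have Arthur parameters of the form
$$(W_F\times\SL_2)\times\SL_2\xrightarrow{\ \psi\times{\rm id}\ }\Gd_X\times\SL_2\longrightarrow\Gd,$$
with $\psi$ tempered. Over $p$-adic fields, Sakellaridis \cite{Sa1,Sa2} has described the unramified spectrum. Particular families have been treated by the theta correspondence or by zeta integrals, for example in \cite{GG} and \cite{BP}. When $H$ is trivial, the assertion for $\phi_\pi$ is a theorem of Gan, Harris and Sawin \cite{GHS}. We know of no earlier result covering all representations and all symmetric pairs.

In this paper we attach to \emph{any} $H$, spherical or not, a rational cocharacter $\kappa$ of $\Gd$ and a reductive subgroup $M$ commuting with it. Both are unchanged by basechange. Theorem \ref{main} says that every distinguished $\pi$ has
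$$\phi_\pi=\phi\cdot\|\cdot\|^{\kappa},\qquad \phi:W_F\rightarrow M,$$
and that $\phi$ comes from a tempered parameter if $\pi$ occurs in $L^2(H(F)\backslash G(F))$. Theorem \ref{symmetric} identifies $M$ and $\kappa$ with the dual group and the Arthur $\SL_2$ for every symmetric pair in odd characteristic.

The proof is global. We approximate $\pi$ by local components of automorphic representations, by the method of Burger, Li and Sarnak \cite{BLS}; compare \cite{PS}, \cite{GLo} and \cite[\S16.3]{SV}. The Chebotarev theorem cannot finish the argument, since it does not separate $\Sp_{2n}$ from $\SO_{2n}$ inside $\GL_{2n}$. Instead, we recover the monodromy group from the dimensions of its spaces of invariants, which are averages of Hecke eigenvalues, as in \cite{La} and \cite{SST}. Averages over the places of degree $n$ can be computed with a level of degree $O(n^3)$, and the error in Deligne's estimate is then $O(n^3q^{-n/2})$. Thus, as in \cite{Pr}, a question on arbitrary representations is reduced to an elementary count over a larger finite field.

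We do not treat fields of characteristic zero, and we obtain a necessary condition for distinction rather than a multiplicity formula. By the dual group we always mean its image in $\Gd$. For spherical varieties which are not symmetric, $M$ is easy to compute in examples, but we do not prove in general that it equals $\Gd_X$.

\section{The dual group of a pair}\label{dual}

Fix maximal tori $T_H\subset T$ of $H$ and $G$ over $\overline F$, and let $W$ be the Weyl group of $G$. Put $\fa=X_*(T)\otimes\R$ and $\fa_H=X_*(T_H)\otimes\R$, and let $\fa_H^+$ be a closed Weyl chamber of $H$. We identify $\fa$ with its dual by a rational $W$-invariant inner product. For $\mu\in\fa$ put
$$\rho_G(\mu)=\frac12\sum_{\alpha>0}|\langle\alpha,\mu\rangle|,$$
the sum being over the positive roots of $G$. Define $\rho_H$ on $\fa_H$ in the same way, and let
$$f(\mu)=2\rho_H(\mu)-\rho_G(\mu),\qquad\mu\in\fa_H.$$
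For real groups, $f\leq0$ is the temperedness criterion of Benoist and Kobayashi \cite{BK}.

\begin{lemma}\label{cone}
With the notation as above:
\begin{enumerate}
\item The function $f(\mu)-\frac12(\mu,\mu)$ attains its maximum on $\fa_H^+$ at a unique point $\kappa$. This point is rational, and $-\kappa\in W\kappa$.
\item We have $f(\mu)\leq(\kappa,\mu)$ on $\fa_H^+$. The subset $\CC$ where equality holds is a convex cone which contains $\kappa$ and lies in one closed Weyl chamber of $G$.
\item The Galois group of any field of definition of $H$, acting on $\fa_H^+$ through its action on conjugacy classes of cocharacters, fixes $\CC$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\fa_H^+$ the function $\rho_H$ is linear and $\rho_G$ is convex. Hence $f$ is concave, positively homogeneous, and piecewise linear with rational coefficients. This gives the existence, uniqueness and rationality of $\kappa$. The function being maximized is even and invariant under the Weyl group of $H$, whose elements are induced by elements of $W$. Therefore $-\kappa\in W\kappa$.

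Maximality along the ray through $\kappa$ gives $f(\kappa)=(\kappa,\kappa)$. Maximality, together with $f(\kappa+\epsilon\mu)\geq f(\kappa)+\epsilon f(\mu)$, gives $f(\mu)\leq(\kappa,\mu)$. For $\mu,\mu'\in\CC$ we then have
$$(\kappa,\mu+\mu')\geq f(\mu+\mu')\geq f(\mu)+f(\mu')=(\kappa,\mu+\mu').$$
So $\CC$ is a convex cone on which $\rho_G$ is additive. Thus no root of $G$ changes sign on $\CC$, which proves (2).

Since $G$ is split, the Galois action moves each $\mu$ within $W\mu$. It preserves $f$ and the inner product, so it fixes $\kappa$ and preserves $\CC$. By (2), distinct points of $\CC$ are not $W$-conjugate, and (3) follows.
\end{proof}

Choose the positive roots of $G$ so that $\CC$ is dominant. The inner product makes $\kappa$ both a rational character and a rational cocharacter of the dual torus $\Td$. Let $\Ld\subset\Gd$ be the Levi subgroup centralizing $\kappa$. We write $V_\lambda$ and $V_\lambda^L$ for the irreducible representations of $\Gd$ and $\Ld$ with highest weight $\lambda$. Put
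$$\Gamma=\{\lambda\in X_*(T_H)\mid \lambda+j\kappa\in\CC\text{ for all large }j\}.$$
This is a monoid of dominant weights of $\Ld$.

For $w\in W_F$, let $\|w\|=q^{\deg w}$, where a geometric Frobenius has degree $1$. Let $d_w$ be the diagonal element of $\SL_2(\C)$ with entries $\|w\|^{\pm1/2}$. A \emph{tempered parameter} is a homomorphism on $W_F\times\SL_2(\C)$ which is algebraic on $\SL_2(\C)$, and continuous and bounded on $W_F$. We can now state the main result, whose proof occupies sections \ref{hecke} and \ref{param}.

\begin{thm}\label{main}
Let $G$ be a split connected reductive group over $F$, and $H$ a connected reductive $F$-subgroup.
\begin{enumerate}
\item There is a reductive subgroup $M\subset\Ld$, unique up to conjugacy in $\Ld$, such that $\dim(V^L_\lambda)^M$ is $1$ for $\lambda\in\Gamma$, and $0$ for all other dominant weights $\lambda$ of $\Ld$.
\item If an irreducible unitary representation $\pi$ is weakly contained in $L^2(H(F)\backslash G(F))$, then there is a tempered parameter $\psi:W_F\times\SL_2(\C)\rightarrow M$ such that, up to conjugacy,
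$$\phi_\pi(w)=\psi(w,d_w)\,\|w\|^\kappa.$$
\item If $\pi$ is any distinguished irreducible representation, then there is a semisimple parameter $\phi:W_F\rightarrow M$ such that, up to conjugacy,
$$\phi_\pi(w)=\phi(w)\,\|w\|^\kappa.$$
\end{enumerate}
\end{thm}

\begin{remark}
Part (2) shows that one cocharacter $\kappa$ accounts for the failure of temperedness throughout $L^2(H(F)\backslash G(F))$. Clozel \cite{Cl} predicted this kind of uniformity from Arthur's conjectures.
\end{remark}

\begin{example}
Let $G=\GL_{2n}$, and let $H$ be $\GL_n\times\GL_n$, or $\GL_n$ over a separable quadratic extension. If $c_1\geq\dots\geq c_{2n}$ are the coordinates of $\mu$ in decreasing order, then
$$2\rho_H(\mu)\leq(n-1)(c_1+c_2)+(n-3)(c_3+c_4)+\cdots,$$
so that $f(\mu)\leq-\frac12\sum_i(c_{2i-1}-c_{2i})$. Hence $\kappa=0$, and $\Gamma$ consists of the dominant weights $(a_1,a_1,\dots,a_n,a_n)$. This gives $M=\Sp_{2n}(\C)$.

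For $\GL_n\subset\SO_{2n+1}$, the same argument with the absolute values of the coordinates gives $\kappa=0$, and $\Gamma$ is generated by the fundamental weights of even index. Therefore $M=\Sp_{2\lfloor n/2\rfloor}(\C)\times\Sp_{2\lceil n/2\rceil}(\C)$. Here $M$ contains $\Td$, so the theorem imposes no condition on unramified representations, although it excludes every irreducible parameter when $n>1$.
\end{example}

\section{Periods of Hecke operators}\label{hecke}

In this section $K$ is a function field with constant field $\F_q$ and adele ring $\A$, and $o$ is a place of degree $1$ with $K_o=F$. We assume that $H$ is defined over $K$. This assumption will be removed in section \ref{param}. Fix a finite set $S$ of places, containing $o$, outside which $H$ is a closed reductive subgroup scheme of $G$ over $\OO_v$. For $v\notin S$, give $G(\OO_v)$ and $H(\OO_v)$ volume $1$.

For a dominant $\lambda\in X_*(T)$, let $\tau_{v,\lambda}$ be the element of the spherical Hecke algebra of $G(K_v)$ whose eigenvalue at the Satake parameter $s$ is
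$$q_v^{-(\kappa,\lambda)}\,\tr(s\mid V_\lambda).$$
Put $d(\lambda)=1$ if $\lambda\in\CC$, and $d(\lambda)=0$ otherwise. The following proposition computes leading terms of the unramified Plancherel measure, which for spherical $X$ is studied in \cite{Sa2} and \cite{BZSV}.

\begin{prop}\label{local}
For fixed $\lambda$, as $q_v\rightarrow\infty$,
$$\int_{H(K_v)}\tau_{v,\lambda}(h)\,dh=d(\lambda)+o(1),\qquad\int_{H(K_v)}|\tau_{v,\lambda}(h)|\,dh=O(1).$$
\end{prop}

\begin{proof}
Let $1_\nu$ be the characteristic function of $G(\OO_v)\nu(\varpi_v)G(\OO_v)$. We have $(\kappa,\nu)\leq(\kappa,\lambda)$ for $\nu\leq\lambda$. So Macdonald's formula for the Satake transform gives
$$\tau_{v,\lambda}=\sum_{\nu\leq\lambda}c_\nu\,q_v^{-(\kappa,\nu)-\rho_G(\nu)}\,1_\nu,$$
a sum over dominant $\nu$, with $c_\lambda=1$ and $c_\nu=O(q_v^{-1})$ for $\nu\neq\lambda$. By the Cartan decomposition of $H(K_v)$,
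$$q_v^{-(\kappa,\nu)-\rho_G(\nu)}\int_{H(K_v)}1_\nu=\sum_\mu q_v^{f(\mu)-(\kappa,\nu)}\bigl(1+O(q_v^{-1})\bigr),$$
where $\mu$ runs over the elements of $\fa_H^+\cap W\nu$ fixed by the Frobenius at $v$. Now $f(\mu)\leq(\kappa,\mu)\leq(\kappa,\nu)$. If the exponent vanishes, then $\mu\in\CC$, so $\mu$ is dominant and equals $\nu$. Conversely, if $\nu\in\CC$, the term $\mu=\nu$ occurs by Lemma \ref{cone}(3), and its exponent vanishes.
\end{proof}

Let $\BB$ be a connected component of the Bernstein variety of $G(F)$, so that regular functions $z$ on $\BB$ are elements of the Bernstein centre. The cuspidal supports of unitary representations have compact closure $\BB^u$ in $\BB$. On $\BB^u$ the regular functions are stable under complex conjugation, hence dense in the continuous functions.

Let $a\in C_c^\infty(G(F))$ belong to the block $\BB$, and suppose that $\Phi(g)=\int_{H(F)}a(hg)\,dh$ has norm $1$ in $L^2(H(F)\backslash G(F))$. Then there is a unique probability measure $m_\Phi$ on $\BB^u$ with
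$$\int z\,dm_\Phi=\langle z\Phi,\Phi\rangle.$$

\begin{prop}\label{global}
Let $\NN\subset\BB$ be an open set with $m_\Phi(\NN)>0$. For all large $n$ there are two places $w_+,w_-$ of degree between $n^3$ and $2n^3$, and an irreducible unitary automorphic representation $\Pi_n$ of $G(\A)$, with the following properties.
\begin{enumerate}
\item $\Pi_n$ is spherical outside $\{o,w_+,w_-\}$. At $w_\pm$ it has a nonzero vector fixed by the pro-$p$ radical of an Iwahori subgroup.
\item The cuspidal support of $\Pi_{n,o}$ lies in $\NN$.
\item For every dominant $\lambda$, and for both $m=n$ and $m=n+1$, the average of the eigenvalues of $\tau_{v,\lambda}$ on $\Pi_n$ over the places $v$ of degree $m$ tends to $d(\lambda)$ as $n\rightarrow\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose the level. Take $T_H\subset T$ defined over $K$, and split by a finite separable extension $K'$. Let $\nu$ be a cocharacter of $T_H$ whose centralizer in $G$ is $Z_G(T_H)$. Let $TN^+$ be a Borel subgroup contained in the parabolic subgroup defined by $\nu$, and $TN^-$ the opposite Borel subgroup. The variety $X$ is affine, so the orbits $x_0N^\pm$ of its base point $x_0$ are closed. We claim that
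\begin{equation}\label{meet}
x_0N^+\cap x_0N^-=\{x_0\}.
\end{equation}
If $\xi$ lies in both orbits, then $\xi\nu(u)$ has limits as $u\rightarrow0$ and as $u\rightarrow\infty$, and is therefore constant. Taking the two limits gives $\xi=x_0n^+=x_0n^-$ with $n^\pm\in N^\pm\cap Z_G(T_H)$. Then $n^+(n^-)^{-1}$ lies in $H\cap Z_G(T_H)=T_H$, which forces $n^\pm=1$.

Fix finitely many regular functions on $X$ over $K'$ defining each of the two orbits, and enlarge $S$ so that all these objects have good reduction outside $S$. Choose distinct places $w_\pm$ which split in $K'$ and have degree between $n^3$ and $2n^3$, together with a place of $K'$ above each. Let $U_{w_\pm}\subset G(\OO_{w_\pm})$ be the inverse image of the reduction of $N^\pm$. At the remaining places $v\neq o$, let $U_v=G(\OO_v)$.

Next we choose an almost invariant compact subset of $[H]=H(K)\backslash H(\A)$. Let $\deg:H(\A)\rightarrow\Hom(X^*_K(H),\Z)$ be the degree map. Its fibres in $[H]$ have finite volume \cite{Ha}. Some lattice $\Lambda$ in the centre of $H(F)$ maps isomorphically onto a subgroup of finite index, so $\Lambda$ permutes the fibres with finitely many orbits. Let $\Omega_n'\subset[H]$ be the set where $|\deg|\leq n^2$.

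Fix a faithful representation of $G$. For an effective divisor $D$, let $H(D)$ be the set of $h\in H(\A)$ such that the entries of $h^{\pm1}$ have poles bounded by $D$. Exhaust one fibre in each $\Lambda$-orbit by compact sets growing slowly enough with $n$, and translate these sets by $\Lambda$. This gives divisors $D_n$ of degree $O(n^2)$ such that the image of $H(D_n)$ covers all but a proportion $o(1)$ of $\Omega'_n$. Let $\Omega_n$ be the part of $\Omega'_n$ so covered. Right translation preserves volume and shifts the degree, so
\begin{equation}\label{folner}
\vol(\Omega_n\cap\Omega_nh)=(1-o(1))\,\vol(\Omega_n),\quad\text{uniformly for }|\deg h|=O(n).
\end{equation}

Put $a_n=a\otimes\bigotimes_{v\neq o}c_v1_{U_v}$, where $c_v>0$ and $c_v^{-2}=\vol(U_v)\,\vol(U_v\cap H(K_v))$. Define a compactly supported function on $G(K)\backslash G(\A)$ by
$$\varphi_n(g)=\vol(\Omega_n)^{-1/2}\int_{\Omega_n}\sum_{\gamma\in G(K)}a_n(x^{-1}\gamma g)\,dx.$$
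Let $R=z\prod_i\tau_{v_i,\lambda_i}$, where the product has at most two factors, $z$ and the $\lambda_i$ are fixed, and the $v_i$ are distinct places of degree $n$ or $n+1$. We claim that, uniformly in the $v_i$,
\begin{equation}\label{moments}
\langle R\varphi_n,\varphi_n\rangle=\langle z\Phi,\Phi\rangle\prod_id(\lambda_i)+o(1).
\end{equation}
Put $b(u)=\int_{G(\A)}(Ra_n)(ug)\overline{a_n(g)}\,dg$. Unfolding gives
$$\langle R\varphi_n,\varphi_n\rangle=\frac1{\vol(\Omega_n)}\int_{\Omega_n\times\Omega_n}\sum_{\gamma\in G(K)}b(x^{-1}\gamma y)\,dx\,dy.$$
The terms with $\gamma\in H(K)$ contribute
$$\int_{H(\A)}b(h)\,\frac{\vol(\Omega_n\cap\Omega_nh^{-1})}{\vol(\Omega_n)}\,dh.$$
We have $\int_{H(\A)}b=\langle z\Phi,\Phi\rangle\prod_i\int_{H(K_{v_i})}\tau_{v_i,\lambda_i}$. By Proposition \ref{local} and \eqref{folner}, this contribution is the right side of \eqref{moments}.

The volume of $\Omega_n$ is bounded below, so the other terms are bounded by a constant times
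$$\sum_{\xi\in X(K),\ \xi\neq x_0}\ \int_{H(D_n)}\beta(\xi y)\,dy,\qquad\text{where }\beta(x_0g)=\int_{H(\A)}|b(hg)|\,dh,$$
and $\beta$ vanishes outside $x_0G(\A)$. The factor of $\beta$ at $w_\pm$ is the characteristic function of $x_0U_{w_\pm}$, and $\beta\leq q^{O(n)}$. The volume of $H(D_n)$ is at most $q^{O(n^2)}$. If $\xi$ contributes, the poles of its coordinates are bounded by one divisor of degree $O(n^2)$. Hence at most $q^{O(n^2)}$ points $\xi$ contribute.

Let $\xi$ be one of them. By \eqref{meet}, for one of the two signs, some defining function $e$ of $x_0N^\pm$ has $e(\xi)\neq0$. Let $w=w_\pm$ have this sign. The divisor of zeros of $e(\xi)$ has degree $O(n^2)$, so $e(\xi)$ is a unit at $w$. Thus $h\mapsto e(\xi h)$ reduces modulo $w$ to a nonzero function of bounded degree on the connected group $H$. It therefore vanishes modulo $w$ on a proportion $O(q_w^{-1})$ of $H(\OO_w)$, which is the factor of $H(D_n)$ at $w$. The whole sum is at most $q^{O(n^2)-n^3}$, and \eqref{moments} follows.

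Now decompose $L^2(G(K)\backslash G(\A))$ as a direct integral of irreducible unitary automorphic representations \cite{MW}. The vector $\varphi_n$ defines a positive measure $P_n$ of mass $1+o(1)$, carried by representations which satisfy (1) and lie in the block $\BB$ at $o$. By \eqref{moments}, the image of $P_n$ in $\BB^u$ converges weakly to $m_\Phi$. So (2) holds on a set whose measure is bounded away from $0$.

Let $V_{\lambda^*}$ be the dual of $V_\lambda$. Since $-\kappa\in W\kappa$, the adjoint of $\tau_{v,\lambda}$ is $\tau_{v,\lambda^*}$, and $d(\lambda^*)=d(\lambda)$ by Proposition \ref{local}. The product $\tau_{v,\lambda}\tau_{v,\lambda^*}$ is a combination, with bounded coefficients, of the $\tau_{v,\nu}$ with $\nu\leq\lambda+\lambda^*$. Let $A_{m,\lambda}$ be the average in (3). Expanding the square and using \eqref{moments}, we obtain
$$\int|A_{m,\lambda}-d(\lambda)|^2\,dP_n\longrightarrow0,$$
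the diagonal terms being negligible because the number of places of degree $m$ tends to infinity. Chebyshev's inequality, and a diagonal argument over the countably many $\lambda$, now give $\Pi_n$.
\end{proof}

\section{Parameters for distinguished representations}\label{param}

We shall use two results from the literature. The first is due to V.~Lafforgue \cite{VL} and to Genestier and Lafforgue \cite{GL}; see also \cite{GHS} and \cite{LH}.

\begin{thm}\label{lafforgue}
The parameters $\phi_\pi$ have the following properties.
\begin{enumerate}
\item They are compatible with normalized parabolic induction, with unramified twists, and with class field theory for tori. On a component $\BB$ of the Bernstein variety they are trivial on a fixed open subgroup $I'$ of inertia, normal in $W_F$, and they define a morphism
$$\BB\longrightarrow\Hom(W_F/I',\Gd)/\!\!/\Gd.$$
\item For an irreducible automorphic representation $\Pi$ of $G(\A)$, there is a continuous homomorphism $\sigma:W_K\rightarrow\Gd(\overline\Q_\ell)$ whose image has reductive Zariski closure. At a place $v$ where $\Pi$ is spherical, $\sigma$ is unramified, and the semisimple part of $\sigma(\Fr_v)$ is the Satake parameter. At every place, the semisimplification of $\sigma|_{W_{K_v}}$ is $\phi_{\Pi_v}$.
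\end{enumerate}
\end{thm}

In these references, (2) is stated for cuspidal representations with central character of finite order. The general case follows from (1), because $\Pi$ is a subquotient of a representation induced from an unramified twist of such a representation of a Levi subgroup.

The second result combines theorems of Grothendieck, of Deligne \cite[1.3.9, 1.8.4 and \S3.3]{De} and of L.~Lafforgue \cite[VII.6]{LL}. Weights are taken with respect to our isomorphism $\overline\Q_\ell\cong\C$.

\begin{thm}\label{deligne}
Let $\mathcal V$ be a lisse Weil sheaf on a smooth affine geometrically connected curve over $\F_q$.
\begin{enumerate}
\item If $\mathcal V$ is semisimple, its geometric monodromy group has semisimple identity component.
\item If $\mathcal V$ is irreducible and its determinant is pure of weight $0$, then $\mathcal V$ is pure of weight $0$.
\item If $\mathcal V$ is pure of weight $0$, the eigenvalues of Frobenius on $H^1_c(\mathcal V)$ have absolute value at most $q^{1/2}$. Moreover, at a point at infinity, the $i$-th graded piece of the monodromy filtration is pure of weight $i$.
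\end{enumerate}
\end{thm}

Let $\sigma_n$ be a parameter of the representation $\Pi_n$ of Proposition \ref{global}. Let $\GG_n$ be the Zariski closure of its image, and $\GG_n'$ the geometric monodromy group. The quotient $\GG_n/\GG_n'$ is diagonalizable. By Theorem \ref{deligne}(1), the connected centre $Z$ of $\GG_n^\circ$ maps by an isogeny onto the identity component of this quotient. In particular, $Z$ is central in $\GG_n$. The image of Frobenius in $\GG_n/\GG'_n$ is uniquely the product of a compact element and the image of $q^{\eta_n}$, with $\eta_n\in X_*(Z)\otimes\R$. Write
$$\sigma_n=\sigma_n^0\cdot\|\cdot\|^{\eta_n}.$$
For an irreducible representation $V$ of $\GG_n$, the sheaf $V\circ\sigma_n^0$ is irreducible and has unitary determinant. By Theorem \ref{deligne}(2), $\sigma_n^0$ is pure of weight $0$ in every representation of $\GG_n$. We conjugate $\sigma_n$ so that $\eta_n$ is a dominant element of $X_*(\Td)\otimes\R=\fa$.

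\begin{prop}\label{weights}
We have $n(\eta_n-\kappa)\rightarrow0$ as $n\rightarrow\infty$.
\end{prop}

\begin{proof}
Put $\delta_n=\eta_n-\kappa$, and let $s_v$ be the Satake parameter of $\Pi_n$ at a place $v$ of degree $n$. By purity, the spectral radius of $y_v=q_v^{-(\kappa,\lambda)}s_v$ on $V_\lambda$ is $q^{n(\delta_n,\lambda)}$.

Fix $\lambda$, and put $D=\dim V_\lambda$. Since $\Pi_n$ is unitary,
$$|\tr(s_v^j\mid V_\lambda)|^2=\tr(s_v^j\mid V_\lambda\otimes V_{\lambda^*}).$$
On $\Td$, the right side is a $W$-invariant sum of $D^2$ characters. By the Weyl character formula, it is a sum of at most $D^2$ terms $\pm\tr(s_v\mid V_\nu)$, each with $(\kappa,\nu)\leq2j(\kappa,\lambda)$. So, for fixed $j$, Proposition \ref{global}(3) shows that the average of $|\tr(y_v^j)|^2$ is at most $D^2+o(1)$.

Fix $J\geq1$, and add these bounds for $j=J,2J,\dots,DJ$. For large $n$ we find a place $v$ with $|\tr(y_v^{iJ})|\leq2D^{3/2}$ for $1\leq i\leq D$. By Newton's identities, the spectral radius of $y_v^J$ is bounded in terms of $D$ alone. Since $J$ is arbitrary,
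\begin{equation}\label{upper}
\limsup_{n}\ n(\delta_n,\lambda)\leq0\quad\text{for every dominant }\lambda.
\end{equation}

Now take $\lambda=J\kappa$, with $J>0$ such that $\lambda$ is integral. As $d(\lambda)=1$, Proposition \ref{global}(3) gives $\dim V_{J\kappa}\cdot q^{nJ(\delta_n,\kappa)}\geq1-o(1)$. The dimension grows polynomially in $J$, and so
\begin{equation}\label{lower}
\liminf_{n}\ n(\delta_n,\kappa)\geq0.
\end{equation}

Suppose that $n|\delta_n|$ is bounded away from $0$ on a subsequence, and let $\delta$ be a limit point of $\delta_n/|\delta_n|$ along it. By \eqref{upper} and \eqref{lower}, we have $(\delta,\kappa)\geq0$, and $(\delta,\lambda)\leq0$ for all dominant $\lambda\in\fa$. Since $\eta_n$ is dominant, $\delta$ is nonnegative on the simple roots which vanish on $\kappa$. Hence $\delta+J\kappa$ is dominant for large $J$. This gives $0\geq(\delta,\delta+J\kappa)\geq1$, a contradiction.
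\end{proof}

\begin{prop}\label{monodromy}
Under the hypotheses of Proposition \ref{global}, there are a reductive subgroup $M\subset\Ld$ with the invariants prescribed in Theorem \ref{main}(1), and a point in the closure of $\NN$ whose parameter has the form given in Theorem \ref{main}(2).
\end{prop}

\begin{proof}
Apply the Jacobson--Morozov theorem in $\GG_n$ to the Frobenius-semisimplified Weil--Deligne representation of $\sigma_n^0$ at $o$. We obtain $\psi_n:W_F\times\SL_2(\C)\rightarrow\GG_n$ such that, up to conjugacy,
\begin{equation}\label{localpar}
\phi_{\Pi_{n,o}}(w)=\psi_n(w,d_w)\,\|w\|^{\eta_n}.
\end{equation}
It maps inertia and $\SL_2(\C)$ into $\GG_n'$, and $g_n=\psi_n(\Fr_o)$ is congruent to $\sigma_n^0(\Fr_o)$ modulo $\GG'_n$. By Theorem \ref{deligne}(3), $\psi_n$ is tempered. Choose a maximal compact subgroup of $\GG_n$ containing $\psi_n(W_F\times\SU_2)$. Its intersection $C_n$ with $\GG_n'$ is a maximal compact subgroup of $\GG'_n$.

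Fix a maximal compact subgroup $L_c$ of $\Ld$ containing that of $\Td$. By Proposition \ref{weights}, the centralizer of $\eta_n$ lies in $\Ld$ for large $n$. After conjugating by an element of this centralizer, we may assume that $C_n$ and $g_n$ lie in $L_c$.

The eigenspace of $\kappa$ in $V_\lambda$ with the largest eigenvalue is $V_\lambda^L$. By purity and Proposition \ref{weights}, the eigenvalue of $\tau_{v,\lambda}$ on $\Pi_n$ is therefore
$$\tr(\sigma_n^0(\Fr_v)\mid V_\lambda^L)+o(1),$$
uniformly for $v$ of degree $m\in\{n,n+1\}$.

The sheaf $V_\lambda^L\circ\sigma_n^0$ is lisse outside $\{o,w_+,w_-\}$. At $w_\pm$, the representation $\Pi_n$ is a subquotient of a principal series induced from a tame character, so the sheaf is tame there. At $o$ its Swan conductor is bounded, by Theorem \ref{lafforgue}(1). The Grothendieck--Ogg--Shafarevich formula gives $\dim H^1_c=O(n^3)$. By the Lefschetz trace formula and Theorem \ref{deligne}(3), the average of the above traces over the places of degree $m$ is
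$$\tr\bigl(g_n^m\mid(V_\lambda^L)^{\GG'_n}\bigr)+O(n^3q^{-n/2}).$$
Comparing with Proposition \ref{global}(3), we find
\begin{equation}\label{coset}
\int_{C_n}\tr(g_n^mc\mid V_\lambda^L)\,dc\longrightarrow d(\lambda),\qquad m=n,\ n+1,
\end{equation}
where compact groups carry the Haar measure of mass $1$.

Pass to a subsequence along which $C_n$ converges in the Hausdorff metric to a closed subgroup $C$ of $L_c$, and along which $g_n\rightarrow g$ and $g_n^n\rightarrow g'$. Any weak limit of the Haar measures of the $C_n$ is carried by $C$ and is $C$-invariant, so it is the Haar measure of $C$. Let $\gamma$ be either $g'$ or $g'g$. By \eqref{coset}, the character of $V^L_\lambda$ has mean $d(\lambda)$ on $\gamma C$, for every $\lambda$ dominant for $\Gd$.

An integral weight $J\kappa$ with $J>0$ is a character of $\Ld$. It has mean $1$ on $\gamma C$, so it is identically $1$ there. Adding a large multiple of it makes any dominant weight of $\Ld$ dominant for $\Gd$. Hence, for every dominant weight $\lambda$ of $\Ld$, the mean of the character of $V_\lambda^L$ on $\gamma C$ is $1$ if $\lambda\in\Gamma$, and $0$ otherwise.

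We claim that $\gamma\in C$. Let $\chi$ be a faithful character of $L_c$, and put $\vartheta=\chi+\bar\chi+2\chi(1)$. This function is nonnegative and attains its maximum only at $1$. Each power $\vartheta^j$ is a character. Since all irreducible characters have nonnegative mean on $\gamma C$, the mean of $\vartheta^j$ on $\gamma C$ is at least its mean on $L_c$. Taking $j$-th roots and letting $j\rightarrow\infty$, we see that $\vartheta$ attains its maximum on $\gamma C$. This proves the claim.

It follows that $g\in C$, and that the complexification $M$ of $C$ has the required invariants. The $\psi_n$ are trivial on $I'$, and the homomorphisms $W_F/I'\times\SU_2\rightarrow L_c$ form a compact space. So a further subsequence of the $\psi_n$ converges to a homomorphism $\psi$. It has values in $C$, because $\psi_n$ maps inertia and $\SU_2$ into $C_n$, and $\psi_n(\Fr_o)\rightarrow g$. We may also assume that the cuspidal supports of the $\Pi_{n,o}$ converge in $\BB^u$. By \eqref{localpar} and Theorem \ref{lafforgue}(1), the limit point has parameter $\psi(w,d_w)\|w\|^\kappa$.
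\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is as in (1), then $\Ld/M$ is a smooth affine spherical variety with a prescribed weight monoid. By Losev's theorem \cite{Lo}, smooth affine spherical varieties with the same weight monoid are equivariantly isomorphic. So $M$ is unique up to conjugacy.

Suppose first that $H$ is defined over a global field $K$ as in section \ref{hecke}. Then $M$ exists, by Proposition \ref{monodromy}. Let $\Theta\subset\BB$ be the set of points whose parameter has the form given in (2). It is the inverse image of a compact set under the morphism of Theorem \ref{lafforgue}(1), and is therefore closed. Proposition \ref{monodromy} shows that $m_\Phi(\NN)=0$ whenever the closure of the open set $\NN$ misses $\Theta$. Thus
\begin{equation}\label{support}
\text{every measure $m_\Phi$ is carried by $\Theta$.}
\end{equation}

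Now let $H$ be arbitrary. The field $F$ is separable over $\F_q(t)$. So there are a smooth connected variety $\mathcal S$ over $\F_q(t)$ and a closed reductive subgroup scheme of $G\times\mathcal S$, whose fibre at some $s\in\mathcal S(F)$ is $H$. By the rigidity of tori, all the fibres $H_{s'}$ have the same $\kappa$ and $\Gamma$. By Hensel's lemma, applied in \'etale coordinates, $s$ is a limit of points $s'$ defined over finite extensions of $\F_q(t)$ inside $F$. The preceding paragraph applies to these $H_{s'}$, and in particular $M$ exists.

Normalize the Haar measures on the $H_{s'}(F)$ by a relative volume form. For $b\in C_c^\infty(G(F))$, the integral of $b$ over $H_{s'}(F)$ is then locally constant in $s'$. For fixed $a$ and $z$, the number $\langle z\Phi,\Phi\rangle$ is such an integral. Hence $m_\Phi$ is the weak limit of the corresponding measures for the groups $H_{s'}$, and \eqref{support} holds for $H$.

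If $\pi$ is weakly contained in $L^2(H(F)\backslash G(F))$, then the Dirac measure at its cuspidal support is a weak limit of positive combinations of the measures $m_\Phi$. So this point lies in $\Theta$, which proves (2).

For (3), let $\Theta'\supset\Theta$ be the set of points of $\BB$ whose parameter has the form given in (3). Let $M'$ be the product of $M$ and the central torus of $\Ld$ generated by $\kappa$. The homomorphisms $\phi\cdot\|\cdot\|^\kappa$, with $\phi$ valued in $M$, form a closed $M'$-stable subvariety of $\Hom(W_F/I',M')$. The group $W_F/I'$ is finitely generated, and the maps $(M')^r/\!\!/M'\rightarrow\Gd^r/\!\!/\Gd$ are finite by a theorem of Vinberg \cite{Vi}. Therefore $\Theta'$ is Zariski closed.

Let $z$ be a regular function on $\BB$ vanishing on $\Theta'$. By \eqref{support}, $z$ annihilates $C_c^\infty(H(F)\backslash G(F))$. Its transpose then annihilates the smooth dual $C^\infty(H(F)\backslash G(F))$, and in particular the compactly supported functions. Transposing again, we see that $z$ annihilates $C^\infty(H(F)\backslash G(F))$. A distinguished representation embeds in this space, so its cuspidal support lies in $\Theta'$.
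\end{proof}

\section{Parameters for symmetric pairs}

In this section $q$ is odd, $\theta$ is an involution of $G$ over $F$, and $H=(G^\theta)^\circ$. The data of section \ref{dual} depend only on roots and cocharacters. The classification of involutions is the same in all characteristics other than $2$ \cite{Sp}, so we may compute them with the corresponding complex pair.

Write $\fg=\fh\oplus\fs$ for the eigenspace decomposition of $\theta$. Let $\fc\subset\fs$ be a Cartan subspace, and $L_X$ its centralizer in $G$. Let $\ft_0\oplus\fc$ be a Cartan subalgebra of $\fg$ with $\ft_0\subset\fh$. Let $\rho_X$ be half the sum of the positive roots of $L_X$. Through the inner product we regard it as an element of $\ft_0$. We recall the dual group as constructed by Knop and Schalke \cite[\S\S7--9]{KS}, following Nadler \cite{Na} and \cite{SV}.

\begin{thm}\label{KS}
There is a connected reductive subgroup $\Gd_X\subset\Gd$ with the following properties. It has a maximal torus whose cocharacters are the weights of $G$ vanishing on $\ft_0$. Its coroots are the primitive vectors of the root lattice of $G$ on the lines spanned by the restricted roots. It centralizes a principal homomorphism $\iota_X:\SL_2(\C)\rightarrow\Ld_X$ whose restriction to the diagonal torus is $2\rho_X$.
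\end{thm}

The result of this section is that these are the objects found in Theorem \ref{main}.

\begin{thm}\label{symmetric}
For a symmetric pair, $(\kappa,M)$ is conjugate to $(\rho_X,\Gd_X)$.
\end{thm}

\begin{proof}
We reduce to the centralizer $G_1$ of $\rho_X$. This Levi subgroup also appears in \cite{Na}, and in Vogan's classification by lowest $K$-types \cite{Vo}. Its Lie algebra contains $\fc$, and the centralizer of $\fc$ in $G_1$ is a torus. Thus $\theta$ is a quasi-split involution of $G_1$. Let $f_1$ be the function $f$ for the pair $(G_1,G_1\cap H)$. We take $T_H$ with Lie algebra containing $\ft_0$, and $\fa_H^+$ containing $\rho_X$.

We first show that
\begin{equation}\label{near}
f(\mu)=(\rho_X,\mu)+f_1(\mu)\quad\text{for $\mu$ near $\rho_X$.}
\end{equation}
The number $2f(\mu)$ is the sum of the positive eigenvalues of $\mu$ on $\fh$, minus the same sum on $\fs$. If $x\in\fc$ commutes with $\mu$, then ${\rm ad}\,x$ identifies $\fh/\fh^x$ with $\fs/\fs^x$. So $f(\mu)$ may be computed in the centralizer $\fg^x$. Taking $x$ generic, we obtain \eqref{near} for $\mu\in\ft_0$, where $f_1$ vanishes.

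The difference $f-f_1$ is linear near $\rho_X$. We may assume that the Lie algebra of $T_H$ is spanned by $\ft_0$ and the Cayley transforms $z_\alpha$ of the coroots of some strongly orthogonal real roots $\alpha$. It therefore suffices to prove \eqref{near} on each $\ft_0+\C z_\alpha$. Taking $x$ generic in $\fc\cap\ker\alpha$, we are reduced to the simple pairs of rank one which have a real root. There are four families, and we use the standard coordinates on $\fa_H$.
\begin{enumerate}
\item For $\SO_{2n}\subset\SO_{2n+1}$, we have $\rho_X=(n-\frac32,\dots,\frac12,0)$. Near this point $f(a)=(\rho_X,a)-\frac12|a_n|$.
\item For $\GL_n\subset\SL_{n+1}$, let $\pm a_i$ be the weights of $\fs$. Then
$$f(a)=\tfrac12\sum_{i<j}|a_i-a_j|-\tfrac12\sum_i|a_i|.$$
At $\rho_X$ the $a_i$ take the values $\frac{n-2}2,\frac{n-4}2,\dots,-\frac{n-2}2$ and one further value $0$. Near this point, the terms which do not vanish at $\rho_X$ add up to $(\rho_X,a)$.
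\item For $\Sp_{2n}\times\Sp_2\subset\Sp_{2n+2}$, we have $\rho_X=(n-1,\dots,1,\frac12;\frac12)$. Near this point $f(a)=(\rho_X,a)-\frac12|a_n-a_{n+1}|$.
\item For $\Spin_9\subset F_4$, we have $\rho_X=\frac14(9,7,3,1)$. Near this point $f(a)=(\rho_X,a)-\frac14|a_1-a_2-a_3+a_4|$.
\end{enumerate}
In each case the remaining terms make up $f_1$, and \eqref{near} follows.

Next we show that $f_1\leq0$, and find its zeros. The function $f_1$ does not depend on the central component, and it is a sum over the $\theta$-simple factors of $G_1$. We consider one factor at a time.

Suppose that $\theta$ is inner on the factor. Being quasi-split, it acts on a root space by $(-1)^{\rm height}$ for a suitable positive system. Let $\rho$ be half the sum of the positive roots, and write the sum of those of even height as $\rho-\xi$. In Bourbaki's notation, $\xi$ is given by the following table. For the exceptional types we list the coefficients of the simple roots.
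$$\begin{array}{ll|ll}
A_{2m}&0&G_2&(1,1)\\
A_{2m-1}&\frac12(\alpha_1+\alpha_3+\dots+\alpha_{2m-1})&F_4&(1,2,3,1)\\
B_n&\frac12(\epsilon_1+\dots+\epsilon_n)&E_6&(0,1,1,1,1,0)\\
C_n&\epsilon_1+\epsilon_3+\epsilon_5+\cdots&E_7&\frac12(2,5,6,8,7,4,3)\\
D_n&\epsilon_{n-1}+\epsilon_{n-3}+\cdots&E_8&(2,4,5,7,6,4,3,1)
\end{array}$$
In every case $\xi$ is a nonnegative combination of simple roots, and $\rho-\xi$ is dominant. Let $\mu$ be dominant for the roots of even height, and let $\mu^+$ be its dominant conjugate. Then
$$f_1(\mu)=\langle\rho-\xi,\mu\rangle-\langle\rho,\mu^+\rangle\leq-\langle\xi,\mu^+\rangle\leq0,$$
and the first inequality is an equality when $\mu=\mu^+$. So, up to conjugacy, the zeros of $f_1$ form the face of the dominant chamber on which $\xi$ vanishes.

Suppose that $\theta$ is outer. Two roots exchanged by $\theta$ contribute equally to $\fh$ and $\fs$, so $f_1$ is computed from the roots fixed by $\theta$. If $\theta$ exchanges two simple factors, there are no such roots, and $f_1=0$. For $\SO_n\subset\SL_n$, the fixed roots span the dual of $\fa_H$ and all occur in $\fs$, so $f_1<0$ away from $0$. The pair $\SO_{2a+1}\times\SO_{2b+1}\subset\SO_{2a+2b+2}$, with $|a-b|\leq1$, has the same function as the inner pair $\SO_{2a}\times\SO_{2b}\subset\SO_{2a+2b}$. The pair of type $C_4\subset E_6$ has the same function as $\SO_4\times\SO_4\subset\SO_8$.

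Thus $f_1\leq0$ always. By \eqref{near}, $\rho_X$ is a local maximum of the concave function $f(\mu)-\frac12(\mu,\mu)$ on $\fa_H^+$. Hence $\kappa=\rho_X$, and $\Ld$ is the dual group of $G_1$. Moreover, $\Gamma$ consists of the dominant weights of $\Ld$ which are conjugate under its Weyl group to a zero of $f_1$.

The middle column of the next table gives generators of the cone of zeros, as fundamental weights $\omega_i$ of the dual factor. The last column gives a connected subgroup of the simply connected dual factor. By Kr\"amer's tables \cite{Kr}, the representations with a vector fixed by this subgroup are exactly those with highest weight in the cone, and the fixed vector is unique up to scalars.
$$\begin{array}{l|l|l}
\text{factor of }G_1&\text{zeros of }f_1&\text{subgroup}\\ \hline
\theta\text{ split}&0&\text{the whole group}\\
\text{two exchanged factors}&(\omega_i,\omega_i)&\text{graph of the Chevalley involution}\\
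A_{2m-1},\ \theta\text{ inner}&\omega_2,\omega_4,\dots,\omega_{2m-2}&\Sp_{2m}\subset\SL_{2m}\\
A_{2m},\ \theta\text{ inner}&\text{all }\omega_i&\Sp_{2m}\subset\SL_{2m+1}\\
D_n,\ \theta\text{ not split}&\omega_1&\Spin_{2n-1}\subset\Spin_{2n}\\
E_6,\ \theta\text{ inner}&\omega_1,\omega_6&F_4\subset E_6
\end{array}$$
So $M$ is generated by the images of these subgroups, together with the central torus of $\Ld$ whose cocharacters are the characters of $G_1$ inverted by $\theta$.

It remains to compare $M$ with $\Gd_X$, which lies in $\Ld$ because it centralizes $\iota_X$. On a suitable system of simple roots of $G_1$ relative to $\ft_0\oplus\fc$, the map $-\theta$ is a diagram involution $\alpha\mapsto\alpha'$. By the table, a conjugate of $M$ has the same maximal torus as $\Gd_X$. Its simple coroots are the $\alpha$ with $\alpha=\alpha'$, and the $\alpha+\alpha'$ with $\alpha\neq\alpha'$. These vectors are primitive in the root lattice of $G_1$, and hence in that of $G$.

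An element of $W$ preserving $\fc$ can be multiplied by an element of the Weyl group of $L_X$ so as to fix $\rho_X$. Hence $G$ and $G_1$ have the same little Weyl group, and so the same lines of restricted roots. Therefore $M$ and $\Gd_X$ have the same root datum on their common maximal torus. By the Weyl integration formula, their spaces of invariants in any representation of $\Ld$ have the same dimension. The uniqueness in Theorem \ref{main}(1) completes the proof.
\end{proof}

Theorems \ref{main} and \ref{symmetric} give the conjecture of Sakellaridis and Venkatesh for symmetric pairs in the following form.

\begin{cor}
Let $F$ be a local field of odd characteristic, $G$ a split connected reductive group over $F$, $\theta$ an involution of $G$ over $F$, and $H=(G^\theta)^\circ$. If $\pi$ is weakly contained in $L^2(H(F)\backslash G(F))$, then there is a tempered parameter $\psi:W_F\times\SL_2(\C)\rightarrow\Gd_X$ such that, up to conjugacy,
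$$\phi_\pi(w)=\psi(w,d_w)\,\iota_X(d_w).$$
If $\pi$ is any distinguished irreducible representation, then, up to conjugacy, $\phi_\pi(w)=\phi(w)\,\iota_X(d_w)$ for a semisimple parameter $\phi:W_F\rightarrow\Gd_X$.
\end{cor}

\end{document}
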